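\documentclass[12pt]{amsart}
\usepackage{amssymb,geometry,hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Int}{int}

\begin{document}

\title[Surfaces of prescribed curvature between barriers]{Surfaces of prescribed curvature between barriers for general curvature functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We look for surfaces on which a general function of the principal curvatures takes prescribed values. In $\R^3$ we prove that two barriers are enough. The radial monotonicity assumption of Caffarelli, Nirenberg and Spruck is removed, and concavity is replaced by a condition which holds for every semialgebraic function. For a class of uniformly elliptic equations the result holds in any Riemannian three-manifold, and also solves a Plateau problem. In $\R^{n+1}$ with $n\ge 3$, barriers are not enough, even for concave curvature functions.
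\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a smooth closed hypersurface embedded in $\R^{n+1}$ ($n\ge2$), and let $\kappa=(\kappa_1,\dots,\kappa_n)$ be its principal curvatures with respect to the outer normal $\nu$, so that spheres have positive curvature. We study the equation
\[
\frac1{F(\kappa(X))}=f(X),\qquad X\in M, \tag{1.1}
\]
where $f$ is a smooth positive function on $\R^{n+1}\setminus\{0\}$. The curvature function $F\in C^\infty(\Gamma)\cap C^0(\overline\Gamma)$ is symmetric and positive on an open, convex, symmetric cone $\Gamma\ne\R^n$ containing the positive cone $\Gamma^+$. A solution is always understood to satisfy $\kappa\in\Gamma$. The usual structure conditions are
\begin{gather*}
\partial F/\partial\lambda_i>0\ \text{ on }\Gamma\ \text{ for all } i, \tag{1.2}\\
F\text{ is homogeneous of degree }k>0,\qquad F=0\text{ on }\partial\Gamma,\qquad F(1,\dots,1)=1, \tag{1.3}\\
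\log F\text{ is concave on }\Gamma. \tag{1.4}
\end{gather*}
Two conditions are usually imposed on $f$. The first says that two spheres, of radii $r_1<r_2$, are barriers:
\[
f(X)\le r_1^k\ \text{ if }|X|=r_1,\qquad f(X)\ge r_2^k\ \text{ if }|X|=r_2. \tag{1.5}
\]
The second is the radial monotonicity
\[
\partial_\rho\bigl(\rho^{-k}f(X)\bigr)>0,\qquad \rho=|X|. \tag{1.6}
\]

Problem 59 of S.-T. Yau \cite{Yau} asks for reasonable conditions under which a function on $\R^3$ is the curvature of a closed surface. Under (1.5) and (1.6), starshaped solutions were found by Bakelman--Kantor \cite{BK} and Treibergs--Wei \cite{TW} for the mean curvature, and by L. Caffarelli, L. Nirenberg and J. Spruck \cite{CNS} for concave curvature functions. Assuming (1.2)--(1.6), A. Fardoun and R. Regbaoui \cite{FR} obtained the solution as the limit of the flow $\partial_tX=(1/F-f)\nu$, and showed that it is the only starshaped one. See \cite{GRW}, \cite{Yan}, \cite{Yang} for recent curvature estimates in the starshaped class.

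Condition (1.6) serves to keep the hypersurface a radial graph, and it is natural to ask whether (1.5) alone gives a solution. Barriers are known to suffice in two situations. The first is that of convex hypersurfaces, where the gradient estimate is automatic; see \cite{G96}, \cite{BIS}, and \cite{GS} for the Plateau problem. The second is that of the mean curvature, where geometric measure theory applies; see \cite{G98}, and the work of Andersson--Metzger \cite{AM} and Eichmair \cite{E} on marginally trapped surfaces. We know of no published result of this kind for general curvature functions whose solutions are neither convex nor graphs. There is then no functional to minimize and no monotonicity formula, and the topology of the solution is not known in advance.

In this paper we show that (1.5) suffices for all $F$ satisfying (1.2)--(1.4) if and only if $n=2$. When $n=2$ we do not need (1.4) either. We only assume that
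\[
\text{the curvature of the plane curve }\{F=1\}\text{ does not change sign outside a compact set.} \tag{1.7}
\]

\begin{theo}
Let $n=2$, let $F$ satisfy $(1.2)$, $(1.3)$ and $(1.7)$, and let $f$ be a smooth positive function satisfying $(1.5)$. Then there is a smooth, closed, connected, embedded surface $M\subset\{r_1\le|X|\le r_2\}$ which encloses the origin and solves $(1.1)$.
\end{theo}

\begin{rem}
Condition $(1.7)$ follows from $(1.4)$, and it holds for every semialgebraic $F$. Up to normalization, examples are $(\lambda_1+c\lambda_2)(\lambda_2+c\lambda_1)$ with $0<c<1$, which satisfies $(1.4)$, and $\lambda_1^3+\lambda_2^3+(\lambda_1+\lambda_2)^3$, which does not.
\end{rem}

When $\Gamma=\Gamma^+$, classical arguments apply. For all other cones, Theorem 1.1 is a special case of a result in a Riemannian three-manifold $N$. For a surface in $N$ with unit normal $\nu$ and principal curvatures $\kappa_1\ge\kappa_2$, set $H=\kappa_1+\kappa_2$ and $\tau=\kappa_1-\kappa_2$. We consider the Weingarten equation
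\[
H=\Phi(X,\nu,\tau), \tag{1.8}
\]
where $\Phi$ is smooth and even in $\tau\in\R$. Let $\Omega\subset N$ be a compact connected domain with smooth boundary, and let $D\Phi$ be the derivative of $\Phi$ in $(X,\nu)$. We assume that, for $X\in\Omega$,
\[
\Phi\ge0,\qquad |\partial_\tau\Phi|<1, \tag{1.9}
\]
and that for some constant $\mu\in[0,1)$, uniformly in $(X,\nu)$,
\[
\partial_\tau\Phi\to\mu,\qquad \tau^{-1}|D\Phi|\to0\qquad\text{as }\tau\to+\infty. \tag{1.10}
\]
Let $\partial\Omega$ be divided into two nonempty open parts $\Sigma_-$, $\Sigma_+$ with common boundary $\gamma$. Here $\gamma$ is a finite, possibly empty, union of disjoint smooth Jordan curves. We orient $\Sigma_-$ by the inner normal and $\Sigma_+$ by the outer normal. The barrier condition is
\[
H\le\Phi\ \text{ on }\Sigma_-,\qquad H\ge\Phi\ \text{ on }\Sigma_+. \tag{1.11}
\]
Let $N_\pm$ be thin open collars over $\Sigma_\pm$ outside $\Omega$, and let $\Omega^*=(\Omega\setminus\gamma)\cup N_-\cup N_+$. We say that a surface \emph{separates $\Sigma_-$ from $\Sigma_+$} if it is the boundary in $\Omega^*$ of an open set which contains $N_-$ and misses $N_+$. It is then oriented by the outer normal of this set.

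\begin{theo}
Assume $(1.9)$--$(1.11)$. Then there is a smooth embedded surface $\Sigma\subset\Omega\setminus\gamma$, with $\overline\Sigma\setminus\Sigma=\gamma$, which separates $\Sigma_-$ from $\Sigma_+$ and solves $(1.8)$. In particular, $\Sigma$ is a closed surface if $\gamma$ is empty.
\end{theo}

Nothing is assumed on the curvature or the topology of $N$. As a consequence we can solve a Plateau problem for Weingarten surfaces.

\begin{cor}
Let $\Phi$ satisfy $(1.9)$--$(1.10)$, and suppose that $H\ge\Phi$ on $\partial\Omega$ for the outer normal. Then for every $\gamma$ as above there is a smooth embedded solution $\Sigma\subset\Omega$ of $(1.8)$ with $\overline\Sigma\setminus\Sigma=\gamma$. If $N=\R^3$ and $\Phi(X,\nu,0)\equiv0$, this applies to every smooth Jordan curve on the boundary of a smooth convex body.
\end{cor}

\begin{rem}
We do not prescribe the topological type of these surfaces, and we do not prove regularity up to $\gamma$.
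\end{rem}

The restriction on the dimension in Theorem 1.1 is necessary.

\begin{theo}
For every $n\ge3$ there are a function $F$ satisfying $(1.2)$--$(1.4)$ and a smooth positive function $f$ satisfying $(1.5)$ such that no bounded $C^2$ domain containing $\{|X|<r_1\}$ has a boundary which solves $(1.1)$.
\end{theo}

To prove Theorem 1.2 we deform the equation, very slowly as $\tau\to\infty$, into a bounded perturbation of the minimal surface equation. We solve the new equation by Perron's method \cite{I}, in a class of sets which are both viscosity subsolutions and one-sided almost minimizers of perimeter. The use of almost minimizers in a nonvariational problem is due to Eichmair \cite{E}. The solutions are smooth and stable, with a uniform area bound. Their curvature is then controlled by a Bernstein theorem for stable surfaces with $H=m\tau$, valid for all $m\in[0,1)$. Its proof combines the symmetrization of Galloway--Schoen \cite{GaS} with the method of Schoen--Simon--Yau \cite{SSY}. For Bernstein theorems on Weingarten multigraphs see \cite{FGM}. The example in Theorem 1.3 is modelled on area minimizing cones \cite{BDG}, \cite{La} and on the subcalibrations of \cite{DP}.

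\section{Preliminaries}

In this section $\Phi$ is any smooth function, even in $\tau$, which satisfies over $\Omega$
\[
|\partial_\tau\Phi|\le\theta<1,\qquad |\Phi|+|D\Phi|\le C_0(1+|\tau|). \tag{2.1}
\]
These bounds follow from (1.9)--(1.10). Let $A=\nabla\nu$ be the second fundamental form and put
\[
W(X,\nu,A)=H-\Phi(X,\nu,\tau).
\]
Since $\tau^2=2|A|^2-H^2$, the function $W$ is smooth. The tensor $a=\partial W/\partial A$ is diagonal in a principal frame $e_1,e_2$, with eigenvalues
\[
a_1=1-\partial_\tau\Phi,\qquad a_2=1+\partial_\tau\Phi. \tag{2.2}
\]
So $W$ is increasing in $A$ and uniformly elliptic. If $\varphi$ is a function with $\nabla\varphi\neq0$, we write $H[\varphi]$, $W[\varphi]$, $\kappa[\varphi]$ for the corresponding quantities of its level sets, oriented by $\nabla\varphi$. Thus $H[\varphi]=\dv(\nabla\varphi/|\nabla\varphi|)$.

Let $\Sigma$ be a smooth solution of $W=0$. On the normal graph of $sw$ over $\Sigma$ we have $W=-sLw+O(s^2)$, where
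\[
Lw=\sum_{i,l}a^{il}\bigl(\nabla_{il}w+(A^2+R_\nu)_{il}\,w\bigr)+\langle D_X\Phi,\nu\rangle w-\langle D_\nu\Phi,\nabla w\rangle \tag{2.3}
\]
and $R_\nu=R(\cdot,\nu)\nu$ is given by the curvature of $N$. This operator is not self-adjoint in general. We call $\Sigma$ \emph{stable} if, for every compact smooth domain $D\subset\Sigma$ and every $w\in C^\infty(D)$,
\[
Lw>0\text{ on }D\ \text{ and }\ w<0\text{ on }\partial D\quad\Longrightarrow\quad w\le0\text{ on }D. \tag{2.4}
\]

We use two known regularity results. The first follows from Nirenberg's estimate in two variables \cite{N} and Caffarelli's perturbation theorem \cite[Theorem 8.1]{CC}. It requires no concavity.

\begin{lem}
Let $G(x,Q)$ be uniformly elliptic, where $x$ is in the unit disc of $\R^2$ and $Q$ is a symmetric matrix. Suppose that $|G(x,0)|\le C$ and $|G(x,Q)-G(y,Q)|\le C|x-y|^\alpha(1+|Q|)$. Then every bounded viscosity solution of $G(x,D^2u)=0$ is $C^{2,\beta}$ on $\{|x|\le1/2\}$. The exponent $\beta>0$ and the bound on the norm depend only on $\alpha$, $C$, $\sup|u|$ and the ellipticity constants.
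\end{lem}

By (2.1), the lemma applies to any $C^{1,\alpha}$ graph which solves $W=0$ in the viscosity sense, if we regard $u$ and $Du$ as given functions of $x$. Such a graph is then smooth by Schauder theory.

We write $P(E)$ for the perimeter of $E$ in $N$, $|E|$ for its volume, and $\spt E$ for the set of points all of whose neighbourhoods meet $E$ in positive volume. Inclusions between sets of finite perimeter are meant up to null sets. Recall that
\[
P(E\cup T)+P(E\cap T)\le P(E)+P(T). \tag{2.5}
\]
The second result is due to De Giorgi, Almgren and Tamanini. See \cite[Theorems 21.8 and 28.1]{M}, and \cite[Appendix A]{E} for Riemannian manifolds.

\begin{lem}
Let $U$ be open in a Riemannian three-manifold. Suppose that $P(E)\le P(T)+\Lambda|E\triangle T|$ whenever $E\triangle T\Subset U$. Then, in $U$, the set $\spt E$ is a closed domain with $C^{1,\alpha}$ boundary, and it coincides with $E$ up to a null set.
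\end{lem}

We also need the usual calibration inequality.

\begin{lem}
Let $T$ and $G$ have finite perimeter, with $G$ relatively compact. Let $\xi$ be a smooth unit vector field near $\overline G$. Suppose that $\xi$ is the outer normal of $G$ at almost every point of the reduced boundary $\partial^*G$ where $T$ has density zero. Then
\[
P(T\cup G)\le P(T)+\int_{G\setminus T}\dv\xi .
\]
\end{lem}

\begin{proof}
By \cite[Theorem 16.3]{M}, up to sets of zero area, $\partial^*(G\setminus T)$ consists of the part $S_1$ of $\partial^*G$ where $T$ has density zero and of a subset $S_2$ of $\partial^*T$, and $\partial^*(T\cup G)=S_1\cup(\partial^*T\setminus S_2)$. By the divergence theorem, the integral is at least $\operatorname{area}S_1-\operatorname{area}S_2$.
\end{proof}

\section{Approximate solutions and area estimates}

In this section we assume (1.9)--(1.11). Fix a smooth function $b:\R\to[0,1]$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. For $j\ge1$, let $\omega_j$ be the odd function with
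\[
\omega_j'(\tau)=b\bigl(j^{-1}\log(|\tau|/j)\bigr).
\]
It is smooth and bounded, and $\omega_j(\tau)=\tau$ for $|\tau|\le j$. Let $Y$ be a smooth vector field with $|Y|\le1$ which equals the inner unit normal on $\partial\Omega$. We set
\[
\Phi_j(X,\nu,\tau)=\Phi(X,\nu,\omega_j(\tau))+j^{-1}\langle Y,\nu\rangle,\qquad W_j=H-\Phi_j. \tag{3.1}
\]
Over $\Omega$, each $\Phi_j$ is bounded, $\Phi_j\ge-1/j$, and (2.1) holds with constants independent of $j$. For large $j$ the barriers are strict:
\[
W_j\le-1/j\ \text{ on }\overline{\Sigma_-},\qquad W_j\ge1/j\ \text{ on }\overline{\Sigma_+}. \tag{3.2}
\]

\begin{prop}
For every large $j$ there is a compact set $E_j\subset\Omega$ such that $\Sigma_j=\partial E_j\setminus\partial\Omega$ has the following properties.
\begin{enumerate}
\item[(i)] $\Sigma_j$ is a smooth surface, closed in $N\setminus\gamma$, and it bounds $E_j\cup N_-$ in $\Omega^*$.
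\item[(ii)] $\Sigma_j$ is a stable solution of $W_j=0$.
\item[(iii)] $P(E_j)+|E_j|\le P(T)+|T|$ whenever $E_j\subset T\subset\Omega$.
\end{enumerate}
Moreover, there are $C,r_0>0$ depending only on $\Omega$ and $N$ such that
\[
\operatorname{area}\bigl(\Sigma_j\cap B_r(X)\bigr)\le Cr^2\qquad\text{for }X\in\Omega,\ r\le r_0. \tag{3.3}
\]
\end{prop}

The set $E_j$ will be the greatest element of a Perron family. Fix $j$. Let $d$ be the signed distance to $\partial\Omega$, positive inside. Choose $\chi\in C^\infty(\partial\Omega)$ with $|\chi|\le1$, positive on $\Sigma_-$, negative on $\Sigma_+$, and having $0$ as a regular value. Extend it to be constant along normals. By (3.2), for small $\delta>0$,
\begin{align*}
W_j[d-2\delta\chi]&<0\quad\text{on }K_2:=\{0\le d\le2\delta\chi\}, \tag{3.4}\\
W_j[-d-\delta\chi]&>0\quad\text{on }O:=\{0\le d<-\delta\chi\}. \tag{3.5}
\end{align*}
Put $K_1=\{0\le d\le\delta\chi\}$ and $\Lambda=1+\sup|\Phi_j|$, the supremum being over $\Omega$. Let
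\[
I(T)=P(T)+|T|,\qquad J(T)=P(T)-\Lambda|T|.
\]
We denote by $\mathcal S$ the family of sets $E$ of finite perimeter, with $K_1\subset E\subset\Omega$, such that:
\begin{enumerate}
\item[(a)] if $\varphi$ is smooth, $\varphi|_{\spt E}$ has a local maximum at $X\in\spt E\setminus K_1$, and $\nabla\varphi(X)\ne0$, then $W_j[\varphi](X)\le0$;
\item[(b)] $J(T\cup E)\le J(T)$ whenever $K_1\subset T\subset\Omega$.
\end{enumerate}
By monotonicity of $W_j$, (a) holds at any point near which $E$ is a smooth domain with $W_j\le0$ on its boundary.

\begin{lem}
The family $\mathcal S$ has a greatest element $E$. It contains $K_2$, and $\spt E\cap O=\emptyset$.
\end{lem}

\begin{proof}
The set $K_2$ satisfies (a) by (3.4). Also $H[d-2\delta\chi]\le\Lambda$ on $K_2$, so Lemma 2.3, with $G=K_2$ and $\xi$ the normalized gradient of $d-2\delta\chi$, gives (b). Hence $K_2\in\mathcal S$.

Both (a) and (b) clearly pass to finite unions. Let $E$ be the union of an increasing sequence $E^i\in\mathcal S$. Taking $T=K_1$ in (b) bounds $P(E^i)$, and by lower semicontinuity $E$ has finite perimeter and satisfies (b). Let $\varphi$ and $X$ be as in (a). Subtracting $\dist(\cdot,X)^4$, we may assume that the maximum is strict. Since $\spt E$ is the closure of $\bigcup\spt E^i$, the functions $\varphi|_{\spt E^i}$ have local maxima at points $X_i\to X$. Hence $W_j[\varphi](X)\le0$, and $E\in\mathcal S$. It follows that $\mathcal S$ has an element $E$ of maximal volume, which contains all the others.

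If $\spt E$ met $O$, then $-d-\delta\chi$ would have a positive local maximum on $\spt E$ at a point of $O$. This contradicts (a) and (3.5).
\end{proof}

\begin{lem}
The greatest element $E$ minimizes $I$ among the sets $T$ with $E\subset T\subset\Omega$.
\end{lem}

\begin{proof}
Let $E^*$ be a minimizer. It is enough to show that $E^*\in\mathcal S$.

Let $K_1\subset T\subset\Omega$ and $T'=T\cup E$. Since $I(T'\cap E^*)\ge I(E^*)$, inequality (2.5) gives $I(T'\cup E^*)\le I(T')$. As $J=I-(\Lambda+1)|\cdot|$, we get $J(T\cup E^*)\le J(T')\le J(T)$. This is (b).

Let $\varphi|_{\spt E^*}$ have a local maximum at $X\notin K_1$, with $\nabla\varphi(X)\neq0$. We may assume that it is strict and that $\varphi(X)=0$. If $X\in\spt E$, then $W_j[\varphi](X)\le0$ because $E\in\mathcal S$. Suppose that $X\notin\spt E$ and $W_j[\varphi](X)>0$. Then $H[\varphi]>-1$ on a small closed ball $B$ around $X$ which misses $\spt E$. Choose $\varepsilon>0$ with $\varphi<-\varepsilon$ on $\partial B\cap\spt E^*$, and let $G=B\cap\{\varphi>-\varepsilon\}$. Then $|G\cap E^*|>0$. Lemma 2.3, applied to the complement of $E^*$ with $\xi=-\nabla\varphi/|\nabla\varphi|$, gives
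\[
P(E^*\setminus G)<P(E^*)+|G\cap E^*|.
\]
Thus $I(E^*\setminus G)<I(E^*)$, a contradiction. This proves (a).
\end{proof}

\begin{proof}[Proof of Proposition 3.1]
Let $E_j=\spt E$. If $T\triangle E\Subset\Int\Omega\setminus K_1$, then $J(E)\le J(T\cap E)$ by (b), and $I(E)\le I(T\cup E)$ by Lemma 3.2. Adding these inequalities and using (2.5), we obtain
\[
P(E)\le P(T)+\Lambda|T\triangle E|.
\]
The set $K_1\cap\Int\Omega$ lies in the interior of $K_2\subset E_j$. So Lemma 2.2 shows that $\Sigma_j$ is a $C^{1,\alpha}$ surface and that $E_j=E$ up to a null set. By Lemma 3.1, $E_j$ contains a neighbourhood of $\Sigma_-$ in $\Omega$ and misses a neighbourhood of $\Sigma_+$. This gives (iii), and also (i) except for smoothness. Taking $T=E_j\cup(B_r\cap\Omega)$ in (iii), we find
\[
\operatorname{area}(\Sigma_j\cap B_r)\le P(B_r\cap\Omega)+|B_r|,
\]
which is (3.3).

We now prove a replacement property. Let $U\Subset\Int\Omega$ be a Lipschitz open set, and let $\varphi$ be smooth and without critical points near $\overline U$. Suppose that
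\[
H[\varphi]\le\Lambda\text{ in }U,\qquad W_j[\varphi]\le0\text{ on }U\cap\{\varphi=0\},\qquad \partial U\cap\{\varphi\le0\}\subset\Int E_j. \tag{3.6}
\]
We claim that $G=U\cap\{\varphi\le0\}$ is contained in $E_j$. The closed set $E_j\cup G$ satisfies (a) at points of $E_j$ because $E_j$ does, and at the other points by (3.6). Lemma 2.3 gives $J(T\cup E_j\cup G)\le J(T\cup E_j)\le J(T)$ for $K_1\subset T\subset\Omega$. So $E_j\cup G\in\mathcal S$, and the claim follows.

Let $X\in\Sigma_j$ and let $\varphi$ be smooth, with $\varphi(X)=0$, $\nabla\varphi(X)\ne0$ and $\{\varphi\le0\}\subset E_j$ near $X$. If $W_j[\varphi](X)<0$, then $\varphi+\dist(\cdot,X)^4-r^4/2$ satisfies (3.6) on $B_r(X)$ for small $r$. This puts $X$ in the interior of $E_j$, which is false. Together with (a), this shows that $\Sigma_j$ is a viscosity solution of $W_j=0$. By Lemma 2.1 it is smooth.

Finally, let $D$ and $w$ satisfy the hypotheses of (2.4). Use normal coordinates $(x,t)$ near $D$, in which $E_j=\{t\le0\}$. Take $U=\Int D\times(-\varepsilon,\varepsilon)$ and $\varphi=t-sw(x)$. We have $H\le\Lambda-1$ on $\Sigma_j$, and $W_j[\varphi]=-sLw+O(s^2)$ on $\{\varphi=0\}$. So (3.6) holds if first $\varepsilon$ and then $s>0$ are chosen small. The claim gives $w\le0$. Hence $\Sigma_j$ is stable.
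\end{proof}

\section{$C^2$-estimates and proof of the existence results}

The constant $\Lambda$ above depends on $j$, so Lemma 2.2 gives no uniform control of $\Sigma_j$. This is supplied by the next proposition. Let $\varrho=\min(1,\dist(\cdot,\gamma))$, with $\varrho=1$ if $\gamma$ is empty.

\begin{prop}
There is a constant $C$ such that $\varrho|A|\le C$ on $\Sigma_j$ for all large $j$.
\end{prop}

We argue by blow-up. Let $\lambda_j\to\infty$. For $t$ in a compact subset of $(0,\infty)$ we have $\omega_j'(\lambda_jt)-\omega_j'(\lambda_j)=O(1/j)$ and $\omega_j(\lambda_jt)\ge\min(j,\lambda_jt)\to\infty$. Pass to a subsequence for which $m=\mu\lim\omega_j'(\lambda_j)\in[0,1)$ exists. By (1.10) and (2.1),
\[
\partial_\tau\Phi_j(\cdot,\lambda_jt)\to m,\qquad \lambda_j^{-1}\Phi_j(\cdot,\lambda_jt)\to mt,\qquad \lambda_j^{-1}D\Phi_j(\cdot,\lambda_jt)\to0. \tag{4.1}
\]
The first limit is locally uniform for $t>0$, and the other two for $t\ge0$. We need a compactness lemma and a Bernstein theorem.

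\begin{lem}
Consider, along a sequence $j\to\infty$, either
\begin{enumerate}
\item the surfaces $\Sigma_j$ in $\Omega^*$, or
\item the surfaces $\Sigma_j$ dilated by $\lambda_j$ in normal coordinates at points $X_j\in\Sigma_j$, where $\lambda_j\varrho(X_j)\to\infty$.
\end{enumerate}
Suppose that their second fundamental forms are locally uniformly bounded. Then a subsequence converges locally in $C^2$ to a properly embedded $C^{2,\beta}$ surface $S$, in $\Omega^*$ or in $\R^3$ respectively. Over each component of $S$ there is either one sheet, or two oppositely oriented sheets bounding a layer of $E_j$.
\end{lem}

\begin{proof}
By the curvature bound and (3.3), the surfaces consist locally of a bounded number of graphs which are bounded in $C^2$. Dilation preserves (2.1), so by Lemma 2.1 these graphs are bounded in $C^{2,\beta}$. A subsequence therefore converges in $C^2$. Every limit sheet has $H\ge0$, because $\Phi_j\ge-1/j$.

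The limit sheets through a point are tangent there, since $\Sigma_j$ is embedded. Take a coordinate cylinder $D_{4r}\times(-4r,4r)$ around this point, with $r$ small. For large $j$, the part of $\Sigma_j$ in it consists of ordered graphs over the disc $D_{4r}$, of height $O(r^2)$.

The open layer over $D_r$ between two consecutive graphs lies in $\Omega$. Otherwise it would meet a ball of radius $r$ disjoint from $\Omega$. This ball misses $\Sigma_j$, so it would lie between the two graphs, which is impossible. Hence the layers are alternately inside and outside $E_j$. If a layer were outside, adding it to $E_j$ would change $P(E_j)+|E_j|$, measured in the rescaled unit of area, by at most $-\pi r^2+O(r^3)$. This contradicts Proposition 3.1 (iii).

So there is either one graph, or two graphs bounding a layer of $E_j$. In the second case, for the upward normal, the upper limit has $H\ge0$ and the lower limit has $H\le0$. They touch, so they coincide by the strong maximum principle.
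\end{proof}

\begin{lem}
Let $0\le m<1$, and let $S\subset\R^3$ be a properly embedded oriented $C^{2,\beta}$ surface with
\[
H=m\tau,\qquad \operatorname{area}(S\cap B_R)=o(R^3)\ \text{ as }R\to\infty.
\]
If the open part $S_0=\{\tau>0\}$ is stable, then $\tau\equiv0$.
\end{lem}

\begin{proof}
On $S_0$ the equation is smooth, and so is the surface. There $a_1=1-m$, $a_2=1+m$, $\kappa_1=a_2\tau/2$ and $\kappa_2=-a_1\tau/2$. The operator (2.3) is
\[
L=\sum a^{il}\nabla_{il}+q,\qquad q=a_1\kappa_1^2+a_2\kappa_2^2=\tfrac12(1-m^2)\tau^2=-2\kappa_1\kappa_2.
\]
We write $\langle\xi,\eta\rangle_a=\langle a\xi,\eta\rangle$, $y=\log\tau$ and $y_i=e_i(y)$.

\emph{Step 1: two identities.} The Codazzi equations $e_1(\kappa_2)=\tau\dv e_1$ and $e_2(\kappa_1)=-\tau\dv e_2$ give
\[
\dv e_i=-\tfrac12a_iy_i,\qquad i=1,2.
\]
The Gauss equation $\kappa_1\kappa_2=-\dv\bigl((\dv e_1)e_1+(\dv e_2)e_2\bigr)$ becomes
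\[
\dv(a\nabla y)=-q. \tag{4.2}
\]
Next, $a=a_2\,\mathrm{Id}-2m\,e_1\otimes e_1$ and $\dv(e_1\otimes e_1)=(\dv e_1)e_1-(\dv e_2)e_2$. Hence
\[
\dv a=m\,aZ,\qquad\text{where }Z=y_1e_1-y_2e_2,\quad |Z|_a=|\nabla y|_a. \tag{4.3}
\]

\emph{Step 2: a stability inequality.} Let $D\subset S_0$ be a compact connected smooth domain. Its boundary is nonempty, because $\kappa_1\kappa_2<0$. Let $v$ be the principal Dirichlet eigenfunction, so that $v>0$ inside $D$ and $Lv=\sigma v$ with $\sigma\in\R$. Suppose that $\sigma>0$. For small $\varepsilon>0$, Hopf's lemma shows that
\[
L(v^{1+\varepsilon})=\bigl((1+\varepsilon)\sigma-\varepsilon q\bigr)v^{1+\varepsilon}+\varepsilon(1+\varepsilon)v^{\varepsilon-1}|\nabla v|_a^2
\]
has a positive lower bound inside $D$. Then, for small $\delta>0$, the function $v^{1+\varepsilon}-\delta$ violates (2.4) on $\{v^{1+\varepsilon}\ge\delta/2\}$. Therefore $\sigma\le0$, and by (4.3) the function $z=\log v$ satisfies
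\[
\dv(a\nabla z)+|\nabla z|_a^2-m\langle Z,\nabla z\rangle_a+q\le0.
\]
Multiply by $\eta^2$, where $\eta$ is Lipschitz with compact support inside $D$, and integrate. We get
\[
\int q\eta^2\le\int2\bigl\langle\nabla\eta+\tfrac m2\eta Z,\eta\nabla z\bigr\rangle_a-\eta^2|\nabla z|_a^2\le\int\bigl|\nabla\eta+\tfrac m2\eta Z\bigr|_a^2. \tag{4.4}
\]
As $D$ is arbitrary, the inequality between the outer terms holds for every Lipschitz $\eta$ with compact support in $S_0$.

\emph{Step 3: conclusion.} Let $\zeta\ge0$ be Lipschitz with compact support in $S$, and define $I_1,I_2,I_3\ge0$ by
\[
I_1^2=\int_{S_0}q\tau\zeta^2,\qquad I_2^2=\int_{S_0}\tau\zeta^2|\nabla y|_a^2,\qquad I_3^2=\int_{S_0}\tau|\nabla\zeta|_a^2.
\]
Multiplying (4.2) by $(\tau-\delta)_+\zeta^2$ gives
\[
\int_{\{\tau>\delta\}}\tau\zeta^2|\nabla y|_a^2=\int q(\tau-\delta)_+\zeta^2-2\int(\tau-\delta)_+\zeta\langle\nabla\zeta,\nabla y\rangle_a .
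\]
Using the Cauchy--Schwarz inequality and letting $\delta\to0$, we see that $I_2<\infty$ and
\[
I_2^2\le I_1^2+2I_2I_3. \tag{4.5}
\]
For $\eta=(\sqrt\tau-\delta)_+\zeta$ we have, by (4.3),
\[
\bigl|\nabla\eta+\tfrac m2\eta Z\bigr|_a\le\sqrt\tau\,\bigl(|\nabla\zeta|_a+\tfrac{1+m}2\zeta|\nabla y|_a\bigr).
\]
So (4.4) gives, as $\delta\to0$,
\[
I_1\le I_3+\tfrac{1+m}2I_2. \tag{4.6}
\]
Since $\frac{1+m}2<1$, (4.5) and (4.6) imply $I_2\le CI_3$, and then $I_1\le CI_3$, with $C=C(m)$. That is,
\[
\int_S\tau^3\zeta^2\le C\int_S\tau|\nabla\zeta|^2.
\]
Take $\zeta=\zeta_R^{3/2}$ with $\zeta_R=\min\bigl(1,(2-|X|/R)_+\bigr)$. H\"older's inequality yields
\[
\int_S\tau^3\zeta_R^3\le C\int_S|\nabla\zeta_R|^3\le CR^{-3}\operatorname{area}(S\cap B_{2R}),
\]
and the right side tends to zero.
\end{proof}

\begin{proof}[Proof of Proposition 4.1]
Otherwise, along a sequence $j\to\infty$, there are $Q_j\in\Sigma_j$ with $(\varrho|A|)(Q_j)\to\infty$. Put $s=\varrho(Q_j)/2-\dist(\cdot,Q_j)$. Let $X_j$ maximize $s|A|$ on the compact set $\Sigma_j\cap\{s\ge0\}$, and let $\lambda_j=|A|(X_j)$. Then $\lambda_js(X_j)\to\infty$, and $|A|\le2\lambda_j$ within distance $s(X_j)/2$ of $X_j$.

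So case (2) of Lemma 4.1 applies. Let $S$ be the component of the limit through the origin. It is two-sided, being properly embedded in $\R^3$. We orient it as the limit of its sheet, or of a fixed one of its two sheets. By (4.1) and (3.3), $S$ satisfies $H=m\tau$ and has at most quadratic area growth. At the origin $|A|=1$, and so $\tau>0$.

Let $D\subset S_0$ be a compact smooth domain. The dilated $\Sigma_j$ contain normal graphs over $D$ which tend to $D$ in $C^2$. By (2.2), (2.3) and (4.1), the coefficients of their linearized operators converge uniformly to those of $L$. A function violating (2.4) on $D$, composed with the nearest point projection, would therefore violate (2.4) on $\Sigma_j$ for large $j$. Hence $S_0$ is stable. This contradicts Lemma 4.2.
\end{proof}

We can now prove the existence results.

\begin{proof}[Proof of Theorem 1.2]
By Proposition 4.1, case (1) of Lemma 4.1 applies. Let $\Sigma$ be the union of the components of $S$ over which there is one sheet. It solves (1.8) by (3.1), and it is smooth by Schauder theory.

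After passing to a subsequence, the characteristic functions of $E_j\cup N_-$ converge on $\Omega^*\setminus S$ to a locally constant function. This function equals $1$ on $N_-$ and $0$ on $N_+$. It jumps across $\Sigma$, and it vanishes on both sides of $S\setminus\Sigma$. Thus $\Sigma$ separates $\Sigma_-$ from $\Sigma_+$, and it is nonempty because $\Omega^*$ is connected. Finally, $\Sigma$ is closed in $\Omega\setminus\gamma$. Each point of $\gamma$ has arbitrarily small neighbourhoods whose intersection with $\Omega^*$ is connected and meets both $N_-$ and $N_+$, hence meets $\Sigma$. So $\overline\Sigma\setminus\Sigma=\gamma$.
\end{proof}

\begin{proof}[Proof of Corollary 1.1]
For the inner normal we have $H\le0\le\Phi$ on $\partial\Omega$, so (1.11) holds. If $\Omega\subset\R^3$ is convex and $\Phi(X,\nu,0)\equiv0$, then (1.9) gives $\Phi\le\tau\le H$ for the outer normal.
\end{proof}

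\begin{proof}[Proof of Theorem 1.1]
Replacing $F$ by $F^{1/k}$, we write (1.1) as $F(\kappa)=\psi$, where $F$ has degree one and $\psi=f^{-1/k}$. The cone is of the form $\Gamma=\{\lambda_1+\lambda_2>\mu|\lambda_1-\lambda_2|\}$ with $0\le\mu\le1$. By (1.2) and (1.3), the curve $\{F=1\}$ is a graph $\lambda_1+\lambda_2=\phi(\lambda_1-\lambda_2)$. The function $\phi$ is smooth, even and positive, and with $F_i=\partial F/\partial\lambda_i$ we have
\[
\phi(0)=2,\qquad \phi'=\frac{F_2-F_1}{F_1+F_2}\in(-1,1),\qquad \lim_{t\to+\infty}\frac{\phi(t)}t=\mu.
\]
By (1.7), $\phi'$ is monotone for large $t$. Hence $\phi'(t)\to\mu$.

\medskip
\noindent\underline{First case}: $\mu<1$. The equation is (1.8) with $\Phi=\psi\,\phi(\tau/\psi)$. Since $D\Phi=(\phi(t)-t\phi'(t))D\psi$ at $t=\tau/\psi$, conditions (1.9) and (1.10) hold on $\Omega=\{r_1\le|X|\le r_2\}$. Condition (1.5) is exactly (1.11). By Theorem 1.2 there is a bounded open set containing $\{|X|<r_1\}$ whose boundary is a smooth solution in $\Omega$. We take for $M$ the outer boundary of the component which contains the origin.

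\medskip
\noindent\underline{Second case}: $\mu=1$. Here $\Gamma=\Gamma^+$, and we follow the estimate of \cite{CNS}. For large $t$ we must have $\phi'>0$ and $\phi''\ge0$. Thus $F_1<F_2$ and $D^2F\le0$ where $\lambda_1/\lambda_2$ is large. At such points $F$ has nonpositive Hessian as a function of the matrix $A=[h_{il}]$.

Fix $r_3\in(r_1,r_2)$ and put $\psi_s=s\psi+(1-s)r_3|X|^{-2}$ for $s\in[0,1]$. Consider a strictly convex radial graph with $r_1\le\rho\le r_2$ and $F(\kappa)=\psi_s$. By convexity $u=\langle X,\nu\rangle\ge r_1$, which bounds $\nabla\rho$. Suppose that $\kappa_1$ is large at a maximum point of $\kappa_1/u$. Then so is $\kappa_1/\kappa_2$, since $\kappa_2\le\psi_s$. At this point, Simons' identity, the concavity just noted and the Weingarten equations give
\begin{align*}
\sum F_i\nabla_{ii}h_{11}&\ge\nabla_{11}\psi_s+\psi_s\kappa_1^2-\kappa_1\sum F_i\kappa_i^2,\\
\sum F_i\nabla_{ii}u&=\langle X,\nabla\psi_s\rangle+\psi_s-u\sum F_i\kappa_i^2.
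\end{align*}
Since $\nabla h_{11}/\kappa_1=\nabla u/u$ and $|\nabla_{11}\psi_s|\le C(1+\kappa_1)$, we obtain
\[
0\ge\sum F_i\nabla_{ii}\log(h_{11}/u)\ge\psi_s\kappa_1-C.
\]
So $\kappa_1\le C$ everywhere, and by (1.3) $\kappa$ stays in a compact subset of $\Gamma^+$. Nirenberg's estimate and Schauder theory bound $\rho$ in every $C^l$, uniformly in $s$.

For $s<1$ both spheres are strict barriers, so $r_1<\rho<r_2$. For $s=0$, looking at the extrema of $\rho$ shows that $\rho\equiv r_3$ is the only solution. Its linearized operator $r_3^{-2}(1-\frac12\Delta_{\mathbb S^2})$ is invertible. The degree theory of \cite{Li} gives a solution for every $s<1$, and we let $s\to1$.
\end{proof}

\section{Higher dimensions and proof of Theorem 1.3}

We construct a closed hypersurface with a conical point, and choose $f$ so that any solution must coincide with it near that point. We write $F[u]=F(\kappa[u])$.

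\begin{proof}[Proof of Theorem 1.3]
\emph{Step 1: the curvature function.} Let $p=n-2$, $c=1/200$ and $\Lambda=p/c^2$. Put $\sigma=\lambda_1+\dots+\lambda_n$ and $\ell_i=\sigma+(\Lambda-1)\lambda_i$. Let $g$ be a smooth even probability density supported in $[-1,1]$, and define on $\R^n$
\[
F(\lambda)=\int_{\R^n}\min_i\bigl(\ell_i+c\sigma t_i\bigr)\,g(t_1)\cdots g(t_n)\,dt.
\]
This function is symmetric, concave and homogeneous of degree one. It is smooth where $\sigma\ne0$, and $F_i\ge1-c$. Moreover,
\[
\min_i\ell_i-c|\sigma|\le F\le\min_i\ell_i,\qquad F=\ell_i\ \text{ if }\ \ell_i+2c|\sigma|\le\min_{l\ne i}\ell_l. \tag{5.1}
\]
Hence $\Gamma=\{F>0\}$ contains $\Gamma^+$ and lies in $\{\sigma>0\}$. With $F_*=F(1,\dots,1)$, the function $F/F_*$ satisfies (1.2)--(1.4) with $k=1$.

\emph{Step 2: the cone.} Write $X=(x,y)\in\R^2\times\R^{n-1}$, with $|x|=r\cos\theta$ and $|y|=r\sin\theta$. Let $\tan\theta_0=c$, $z=c|x|/|y|$ and $u_0=|y|^3-c^3|x|^3$. The level sets of the $C^2$ function $u_0$ have the principal curvatures
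\[
\alpha=\frac1{|y|\sqrt{1+c^2z^4}}\quad(p\text{ times}),\qquad \beta=-c^2z\,\alpha,\qquad \kappa_0=-\frac{2c^2z(1-z^3)}{1+c^2z^4}\,\alpha .
\]
They correspond to the rotations of $y$, the rotations of $x$, and the profile curve. The linear form attached to $\beta$ is
\[
\ell:=\kappa_0+p\alpha+\Lambda\beta=\alpha(1-z)\Bigl(p-\frac{2c^2z(1+z+z^2)}{1+c^2z^4}\Bigr). \tag{5.2}
\]
The fraction is at most $6\sqrt c<1/2$, and $\ell=-\Lambda/|x|$ where $y=0$. So $r\ell$ has the sign of $\theta-\theta_0$, and has positive derivative at $\theta_0$.

For $z\le1$ we have $0<\sigma\le p\alpha$ and $2z(1-z^3)<0.95$. Hence all the other forms $\ell_i$ are at least $p\alpha/25$. By (5.1), $F[u_0]=\ell$ if $\ell\le p\alpha/50$, and $F[u_0]>0$ otherwise. For $z>1$ we have $F[u_0]\le\ell<0$. Thus $rF[u_0]$ is a continuous function of $\theta$ with the sign of $\theta-\theta_0$. Also $F=\ell$ near the curvature vector of the cone $\{\theta=\theta_0\}$.

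\emph{Step 3: bending the cone.} Let $\mathcal D=r\,d/dr$. On a hypersurface $\theta=\theta_0+\vartheta(r)$, the quantity $r\ell$ is a smooth function of $(\vartheta,\mathcal D\vartheta,\mathcal D^2\vartheta)$. It vanishes at the origin, where its linear part is
\[
-\bigl(\mathcal D^2+(p+\Lambda+1)\mathcal D+2(p+\Lambda)\bigr)\vartheta .
\]
The equation $r\ell=r$, together with $\mathcal Dr=r$, is therefore an autonomous system for $(r,\vartheta,\mathcal D\vartheta)$. At the origin it has the eigenvalue $1$, and two eigenvalues with negative real part which belong to the plane $\{r=0\}$. Its unstable manifold gives a smooth function $\vartheta(r)$, with $\vartheta(0)=0$, for which $\ell=1$.

Let $\chi(\theta)$ be a cutoff function supported in $(0,\pi/2)$ and equal to $1$ near $\theta_0$. Put
\[
u(r,\theta)=u_0\bigl(r,\theta-\chi(\theta)\vartheta(r)\bigr).
\]
Then $r\kappa[u]-r\kappa[u_0]\to0$ uniformly as $r\to0$. Near $(0,\theta_0)$, the function $rF[u]-r=r\ell-r$ is smooth in $(r,\theta)$, has positive $\theta$-derivative, and vanishes where $u=0$. With Step 2, this gives $R>0$ such that
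\[
Du\ne0\ \text{ and }\ F[u]-1\text{ has the sign of }u\qquad\text{for }0<|X|\le R. \tag{5.3}
\]
We also take $R$ so small that $\partial_\theta u>0$ for $0<\theta<\pi/2$.

\emph{Step 4: closing the hypersurface.} For small $\varepsilon>0$, on the compact set $Q=\{R/4\le|X|\le R,\ u\ge-\varepsilon\}$ we have $y\neq0$ and $\kappa[u]\in\Gamma$, and $Du$ is never a negative multiple of $X$. Let $u_1=e^{C_1u}-1$. As $C_1\to\infty$, the $n$ smallest eigenvalues of $D^2u+C_1Du\otimes Du$ tend to $|Du|\kappa[u]$. By interlacing, for large $C_1$ the restriction of $D^2u_1$ to any hyperplane has eigenvalues in $\Gamma$, at every point of $Q$. The same holds for $u_2=C_2(|X|^2-R^2/4)$, where $C_2>0$ is chosen so that $u_2>u_1+1$ on $\{|X|=R\}$.

Let $\eta>0$ be small, and let $\omega$ be a smooth even convex function with $\omega(t)=|t|$ for $|t|\ge\eta$. Define
\[
v=\tfrac12\bigl(u_1+u_2+\omega(u_1-u_2)\bigr)\ \text{ for }|X|\le R,\qquad v=u_2\ \text{ for }|X|\ge R.
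\]
Then $v=\max(u_1,u_2)$ where $|u_1-u_2|\ge\eta$. In particular $v=u_1$ near the origin. A point with $v\ge0$ and $|u_1-u_2|\le\eta$ lies in $Q$. At such a point, for some $s\in[0,1]$,
\[
Dv=sDu_1+(1-s)Du_2\ne0,\qquad D^2v\ge sD^2u_1+(1-s)D^2u_2.
\]
The symmetric matrices with eigenvalues in $\Gamma$ form a convex cone. So $Dv\ne0$ and $F[v]>0$ on $\{v\ge0\}\setminus\{0\}$. Moreover $v$ is smooth near $\{v=0\}\setminus\{0\}$, since this set meets the axes only where $v=u_2$ locally.

\emph{Step 5: the prescribed function.} Let $V_0$ be the component of $\{v<0\}$ which contains $\{u<0\}$ near the origin. The critical points of $v$ in $V_0$ lie in a nonempty compact connected set $K\subset V_0$. Fix $X_0\in K$ and $0<r_1<\dist(K,\partial V_0)$, and let $U$ be the open $r_1$-neighbourhood of $K$. Take $r_2$ so large that $\{v\le0\}\subset B_{r_2}(X_0)$. There is a smooth function $\psi>0$ on $\R^{n+1}$ with
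\begin{gather*}
\psi<F[v]\ \text{ on }\{v>0\},\qquad \psi>F[v]\ \text{ on }V_0\setminus U, \tag{5.4}\\
\psi>F_*/r_1\ \text{ on }\overline U,\qquad \psi<F_*/r_2\ \text{ on }\partial B_{r_2}(X_0). \tag{5.5}
\end{gather*}
Indeed, by a partition of unity it suffices to find $\psi$ locally. Near the origin we take $\psi=1$, by (5.3). Near the other points of $\{v=0\}$ we take $F[v]-v$. Elsewhere we take a small or a large constant. With the origin moved to $X_0$, the function $f=F_*/\psi$ satisfies (1.5), and (1.1) for $F/F_*$ reads $F(\kappa)=\psi$.

\emph{Step 6: nonexistence.} Let $V\supset B_{r_1}(X_0)$ be a bounded $C^2$ domain with $F(\kappa)=\psi$ on $\partial V$. A positive maximum of $v$ on $\overline V$ would lie on $\partial V$. There $\psi=F(\kappa)\ge F[v]$, contrary to (5.4). So $V\subset\{v\le0\}$.

By (5.5), a ball of radius $r_1$ centred in $K$ and contained in $V$ cannot touch $\partial V$. Since $K$ is connected, $U\subset V$. If $V_0\not\subset V$, then $v$ has a negative minimum on $\overline{V_0}\setminus V$. It is attained at a point of $V_0\setminus U$, where $Dv\neq0$, so this point lies on $\partial V$. There $\psi=F(\kappa)\le F[v]$, again contrary to (5.4).

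Thus $\{u<0\}\subset V\subset\{u\le0\}$ near the vertex $X=0$. The tangent cone of $\overline V$ at this point is $\{|y|\le c|x|\}$, which is impossible for a $C^2$ domain. The proof of Theorem 1.3 is complete.
\end{proof}

\end{document}
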